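\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\HY}{{\mathbb H}}
\newcommand{\MM}{{\mathbb M}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\Hess}{Hess}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem*{lemmar}{Reflection Lemma}
\newtheorem*{lemmab}{Barrier Lemma}
\newtheorem*{lemmac}{Core Lemma}
\newtheorem{remark}{Remark}[section]

\title[Minimal embeddings of $\R^n$ in a slab]{Properly embedded minimal $\R^n$'s in a slab of $\R^{n+1}$ and of $\HY^n\times\R$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

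\begin{abstract}
We prove that for all large $n$ there is a non-flat properly embedded minimal hypersurface in a slab of $\R^{n+1}$ that is diffeomorphic to $\R^n$. Hence the one-sided curvature estimate fails for embedded minimal balls of high dimension. For large even $n$ we also obtain proper minimal embeddings of $\R^n$ in $\HY^n\times\R$ that are not graphs, in slabs whose height is an arbitrarily small fraction of the critical height $\pi/(n-1)$.
\end{abstract}
\maketitle

\section{Introduction}

A basic question about minimal hypersurfaces is whether the simplest topology, together with confinement to a slab, forces a hypersurface to be a graph. For surfaces it does. In $\R^3$, a proper minimal surface in a half-space is a plane \cite{HM}. The one-sided curvature estimate of Colding and Minicozzi \cite{CM4} is a local version for embedded minimal disks: a disk that lies on one side of a plane, and comes close to it far from its own boundary, is a graph there. This estimate is a key to the uniqueness of the helicoid \cite{MR}. In $\HY^2\times\R$, the Slab Theorem of Collin, Hauswirth and Rosenberg \cite{CHR} says that a properly embedded minimal plane in a slab of height less than $\pi$ is an entire graph. It also says that proper annular ends in such a slab have no vertical tangent planes near infinity. See \cite{Li,FMMR} for extensions.

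For $n\geq3$ the catenoid of $\R^{n+1}$ is simply connected and lies in a slab, so the natural hypothesis is that the hypersurface be diffeomorphic to $\R^n$. Colding and Minicozzi \cite{CM} proved that proper minimal hypersurfaces in a slab have Euclidean volume growth. Using this, Aryan and McWeeney \cite{AM} obtained the slab theorem in $\R^4$: a connected properly embedded minimal hypersurface in a slab, with $H_2(\Sigma;\mathbb Z_2)=0$, is a hyperplane. They observe that more homology groups would have to be controlled in higher dimensions, and leave that case open. In $\HY^n\times\R$ the role of $\pi$ is played by $\pi/(n-1)$, the supremum of the heights of the catenoids \cite{BS}.

We will show that in high dimensions even the topology of $\R^n$ is not enough, in either space.

\begin{theorem}\label{thmH}
Let $\delta>0$. For every sufficiently large even $n$, there is a properly embedded minimal hypersurface $\Sigma\subset\HY^n\times\R$, diffeomorphic to $\R^n$ and contained in a slab of height $\delta\pi/(n-1)$, that is not a graph. The set where $\Sigma$ has a vertical tangent hyperplane is unbounded.
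\end{theorem}

\begin{theorem}\label{thmE}
There is $n_0$ such that for every $n\geq n_0$, a slab of $\R^{n+1}$ contains a non-flat properly embedded minimal hypersurface, with bounded curvature, that is diffeomorphic to $\R^n$.
\end{theorem}

\begin{corollary}
Let $n\geq n_0$ and $\eps>0$. There is an embedded minimal $n$-ball in $\overline B_1\cap\{0<t<\eps\}\subset\R^n\times\R$, with boundary in $\partial B_1$, that has a vertical tangent hyperplane and $|A|>1/\eps$ at a point of $B_\eps$.
\end{corollary}

Here is the shape of the Euclidean example when $n=2p$. Far from the origin it has three horizontal sheets. The top and middle sheets are joined by a neck asymptotic to $\R^p\times(\text{catenoid})$. The middle and bottom sheets are joined by a second such neck, along the orthogonal $p$-plane. The necks meet near the origin in such a way that their topology cancels.

The examples are $O(p)\times O(p)$-invariant. We construct one half, bounded by the Simons cone, and reflect it, much as the Enneper type surface of \cite{CHR} is obtained by reflection. In $\R^{n+1}$ this half solves the symmetric minimal surface equation studied by Fouladgar and Simon \cite{FS}. For large $p$ that equation resembles the equation of translating solitons, and the shape was suggested by the pitchfork translators of Hoffman, Mart\'\i n and White \cite{HMW}, although we do not use them. In $\HY^n\times\R$ explicit barriers suffice. In $\R^{n+1}$ the necks are unstable, so we use barriers in a bounded range and match with a perturbation argument outside it.

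\begin{remark}
The dimensions given by the proofs are very large and we do not compute them. We do not determine the first dimension in which the slab theorem fails; in $\R^{n+1}$ it is at least $n=4$, by \cite{AM}.
\end{remark}

\section{The Reflection Lemma}

Throughout, $n=2p$ and $m=p-1$ is large. Let $\MM$ be the simply connected $n$-manifold of constant curvature $-\kappa^2$, $0\leq\kappa\leq1$. Put
$$\sn u=\kappa^{-1}\sinh\kappa u,\qquad \cs u=\cosh\kappa u,\qquad \ct=\cs/\sn,$$
with $\sn u=u$ if $\kappa=0$. Projection of the hyperboloid model gives coordinates $z=(x,y)\in\R^p\times\R^p$ on $\MM$ with
\begin{equation}\label{coord}
\langle\nabla z^i,\nabla z^j\rangle=\delta^{ij}+\kappa^2z^iz^j,\qquad \Hess z^i=\kappa^2z^i\langle\cdot,\cdot\rangle .
\end{equation}
Let $a=|x|$, $b=|y|$, and let $t$ be the height in $\MM\times\R$. All functions of $x$ will depend only on $a$. A smooth positive function $f(x,t)=f(a,t)$ is a \emph{solution} if $\{b=f(a,t)\}$ is minimal in $\MM\times\R$.

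\begin{lemmar}
Let $f$ be a solution on $\R^p\times(0,h)$ such that:
\begin{enumerate}
\item $f$ is continuous up to $t=0$, smooth up to $t=0$ for $a>0$, and $f(a,0)=a$;
\item $f\to\infty$ as $t\to h$, locally uniformly in $a$;
\item $f^2\geq a^2-a^4+t/100$ for small $a$;
\item $f(a,h/2)<2$ for all $a$.
\end{enumerate}
Let $M=\{b=f(a,t),\ 0\leq t<h\}$ and $\iota(x,y,t)=(y,x,-t)$. Then $\Sigma=M\cup\iota(M)$ is a smooth properly embedded minimal hypersurface in $\{|t|<h\}$, diffeomorphic to $\R^n$. It is not a graph, and its vertical points form an unbounded set.
\end{lemmar}

\begin{proof}
By (1) and (2), $M$ is closed, and
$$(x,y,t)\mapsto\Big(x,\big(|x|+\tfrac t{h-t}\big)\tfrac y{|y|}\Big),\qquad 0\mapsto0,$$
is a homeomorphism from $M$ to $\{b\geq a\}\subset\R^n$. It is the identity on the cone $\{a=b,\ t=0\}=M\cap\iota(M)$. Hence $\Sigma$ is closed and homeomorphic to $\R^n$. In the orbit space, $\iota$ is the half-turn about the geodesic $\{a=b,\ t=0\}$. So the two halves have opposite conormals, and $\Sigma$ is smooth and minimal away from the origin.

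Let $R$ be the distance to the origin. Since ${\rm div}_\Sigma(R\nabla R)\geq n$, the divergence theorem on $\Sigma\cap\{s'<R<s\}$, with $s'\to0$, shows that $V(s)={\rm Vol}(\Sigma\cap B_s)$ is finite and $nV\leq sV'$; the inner boundary term has the favorable sign. Thus $V(s)=O(s^n)$ and $\Sigma$ is stationary across the origin.

By (3), blow-ups of $M$ at the origin are supported in $\{t=0,\ b\geq a\}$, and those of $\iota(M)$ in $\{t=0,\ b\leq a\}$. By the constancy theorem \cite{Si}, a tangent cone of $\Sigma$ is $\{t=0\}$ with some multiplicity $N\geq1$. The corresponding limit of $M$ is $\{t=0,\ b\geq a\}$ with multiplicity $N$. The first variation of $M$ is bounded by the measure of its boundary cone, counted once, and this bound passes to the limit. So $N=1$, and $\Sigma$ is smooth at the origin by Allard's theorem \cite{Si}. A smooth manifold homeomorphic to $\R^n$, $n\geq5$, is diffeomorphic to it \cite{St}.

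Finally, for each $a\geq3$, the function $f(a,\cdot)$ has an interior minimum by (4), and it takes the value $2$ at least twice.
\end{proof}

\section{The Barrier Lemma}

For a function $\Phi$ on $\MM\times\R$ let
$$\cS\Phi=|\nabla\Phi|^2\Delta\Phi-\Hess\Phi(\nabla\Phi,\nabla\Phi).$$
Suppose $\{b=f\}$ is locally $\{\Phi=0\}$, with $\partial_b\Phi<0$. We call $f$ a strict subsolution if $\cS\Phi>0$ there, and a strict supersolution if $\cS\Phi<0$. A \emph{lower barrier} is a positive locally Lipschitz function that is touched from below, at each point, by a strict subsolution. \emph{Upper barriers} are defined in the same way. Our barriers will be maxima or minima of several smooth pieces. Each piece has to be checked only where it is \emph{active}, that is, equal to the barrier.

Introduce Fermi coordinates by $a=\sn q$, $b=\cs q\,\sn s$. Then $\{b=f\}$ becomes a Killing graph $s=w(x,t)$ in $\MM^{p+1}\times\R$ over a domain of $\MM^p\times\R$. It has to be critical for the volume weighted by $b^m$. With $W^2=1+\cs^2q\,|\nabla w|^2$, the equation is
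\begin{equation}\label{pde}
\Delta w-\frac{\cs^2q}{W^2}\Hess w(\nabla w,\nabla w)+\Big(p+\frac1{W^2}\Big)\langle\nabla\log\cs q,\nabla w\rangle=\frac{m\ct w}{\cs^2q}.
\end{equation}
When $\kappa=0$ we have $w=f$.

\begin{lemmab}
Let $D\subset\R^p\times(0,h)$ be a smooth compact invariant domain whose section in the $(q,t)$-plane, $q\in\R$, is convex. Let $f_-\leq f_+$ be lower and upper barriers on $D$. Let $\Psi:C^0(D)\to C^0(\partial D)$ be continuous, with image bounded in $C^{2,1/2}$, and suppose $f_-\leq\Psi[f]\leq f_+$ for all $f$. Then there is a solution $f$ on $D$ with $f_-\leq f\leq f_+$ and $f=\Psi[f]$ on $\partial D$.
\end{lemmab}

\begin{proof}
Express everything in the variable $s$, so that $f_\pm$ become $w_\pm$. Let
$$\Gamma(x,t,s)=m\ct\big(\max(w_-,\min(s,w_+))\big).$$
This function is positive, bounded and Lipschitz. For $0\leq\sigma\leq1$, replace $m\ct w$ in \eqref{pde} by $\sigma\Gamma(x,t,w)$ and prescribe the boundary values $\sigma\Psi$. The left side of \eqref{pde} involves only derivatives of $w$. So for $\sigma=1$ neither $w_--w$ nor $w-w_+$ has a positive maximum, and $w$ solves the original problem.

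Freezing $w$ in the coefficients, in $\Gamma$ and in $\Psi$ defines a compact map on $C^{1,\beta}(D)\times[0,1]$ which vanishes for $\sigma=0$. By the Leray--Schauder theorem and the H\"older estimate for the gradient \cite[Theorems 11.6 and 13.7]{GT}, it suffices to bound $|w|+|\nabla w|$ for all solutions of these problems.

Constants are supersolutions and large multiples of $q^2$ are subsolutions, so $|w|$ is bounded. The distance $d$ to $\partial D$ satisfies $\Delta d\leq0$ and $\langle\nabla q,\nabla d\rangle\leq0$ near $\partial D$. Hence the usual barriers $\sigma\Psi\pm C_1^{-1}\log(1+C_2d)$ bound $|\nabla w|$ on $\partial D$ \cite[Chapter 14]{GT}.

The mean curvature vector of the Killing graph is the normal part of $Y=m\nabla\log\cs q+\sigma\Gamma\nabla s$. So $\theta=\langle N,\partial_s\rangle>0$ satisfies
$$\Delta\theta+\langle Y,\nabla\theta\rangle+(|A|^2+{\rm Ric}(N,N))\theta=\theta\langle\nabla_NY,N\rangle-\langle[\partial_s,Y],N\rangle$$
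on the graph. The bracket is a bounded multiple of $\partial_s$, so $\Delta\theta+\langle Y,\nabla\theta\rangle\leq C\theta$. (Third derivatives of $w$ are locally integrable to every power, which is enough for the maximum principle.) On the graph, $\Delta s$ is bounded, and $|\nabla s|$ is bounded below where $\theta$ is small. Hence, for large $\Lambda$, $\theta$ is bounded below at an interior minimum of $\theta e^{-\Lambda s}$. This bounds $|\nabla w|$.
\end{proof}

\begin{remark}\label{limit}
\rm Both gradient estimates can be localized. For the first, add a multiple of the squared distance from the boundary point to the barrier; for the second, use Korevaar's cutoff \cite{Ko}. So solutions that stay between two positive constants near a point subconverge there in $C^2$. The same holds at a boundary point, if the boundaries converge smoothly and the boundary values are bounded in $C^{2,1/2}$.

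At $(a,t)=(0,0)$ we will have no positive lower bound. But the upper logarithmic barrier needs none, because the right side of \eqref{pde} is positive. If the solutions are locally bounded and their boundary values converge uniformly to $a$, we apply this barrier to $\sqrt{a^2+\delta}$ and let $\delta\to0$. It follows that the limit $f$ tends to $0$ at $(0,0)$.
\end{remark}

We now describe the neck. Use Fermi coordinates $b=\sn\rho$, $a=\cs\rho\,\sn r$ about $\{y=0\}$, and put
$$H(\rho)=\Delta\rho=m\ct\rho+p\kappa^2/\ct\rho\ \geq\ m/\rho .$$
Let $\Phi=G(t)-\eps(r)-\rho$, where $G''=K(1+G'^2)$ and $K=K(t)\geq0$. Write $\varsigma=\cs\rho$ and $W^2=|\nabla\Phi|^2=1+G'^2+\eps'^2/\varsigma^2$. A direct computation gives
\begin{equation}\label{fermi}
\begin{split}
\frac{\varsigma^2\cS\Phi}{W^2}={}&\varsigma^2(K-H(\rho))-m\ct(r)\,\eps'\\
&+\frac{(KG'^2-\kappa^2/\ct\rho)\,\eps'^2-(1+G'^2)\eps''}{W^2}.
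\end{split}
\end{equation}
The last fraction is at least $-\kappa\eps'^2-\max(\eps'',0)$.

In particular the tube $\rho=c(t)$ is minimal if $c''=(1+c'^2)H(c)$. We take the solution with minimum $c(h/2)=1$ and maximal interval $(0,h)$; this defines $h$. We have
$$\sqrt{1+c'^2}=\exp\int_1^cH\geq c^m,$$
and $c\to\infty$ at both ends of the interval. Putting $c'=\tan\vartheta$ gives $h=\int_{-\pi/2}^{\pi/2}d\vartheta/H(c)$, with $1\leq c\leq(\sec\vartheta)^{1/m}$. By dominated convergence, $hH(1)\to\pi$ as $m\to\infty$. Note that $m\leq H(1)=m(1+O(\kappa^2))$.

Let $\mu=\pi(1-1/m)/h$, so that $\mu/H(1)\to1$, and let
$$g(t)=\frac2\mu\log\frac{\cos(\mu h/2)}{\cos(\mu(t-h/2))},\qquad 0\leq t\leq h .$$
Then $g\leq0$, $g\to0$ uniformly as $m\to\infty$, and $g''=\mu(2+g'^2/2)$. With $\eta=1/100$ define
$$F_1=1-e^{-a^2}+g(t),\qquad F_2=a^2-a^4+\eta(t+mt^2).$$
Let $f_0=\sqrt{\max(F_1,F_2)}$ for $a\leq1/20$, and $f_0=\sqrt{F_1}$ for $1/20\leq a\leq7$. For large $m$ we have $F_1>F_2$ at $a=1/20$. We will use the following bounds, in which $\delta_0>0$ is an absolute constant:
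\begin{equation}\label{f0}
\begin{gathered}
f_0\leq1-e^{-49}/2,\qquad f_0<\sqrt{a^2+t}\ \text{ if } t>0,\\
f_0\geq9/10\ \text{ if } a\geq2,\qquad f_0\geq\delta_0m^{-1/2}\ \text{ if } t\geq h/2 .
\end{gathered}
\end{equation}

\begin{lemmac}
There is $\kappa_0>0$ such that, for each $\kappa\leq\kappa_0$ and all large $m$, $f_0$ is a lower barrier on $\{a\leq7,\ 0<t<h\}$.
\end{lemmac}

\begin{proof}
Both pieces are given by a function $\Phi=A(a)+G(t)-b^2$ with $A''=2+O(a^2)$. We first compute $\cS\Phi$ in the Euclidean metric. With $Q=A'^2+4b^2$,
\begin{equation}\label{quad}
\cS\Phi=G''Q+m(A'/a-2)(G'^2+Q)+(A''-2)G'^2+4b^2A''-2A'^2 .
\end{equation}
We claim that at active points, for an absolute constant $\delta_1>0$,
\begin{equation}\label{margin}
\cS\Phi\geq\delta_1m(a^2+b^2)(1+G'^2).
\end{equation}

For $F_2$ we have $A'/a-2=-4a^2\geq-\eta$, $G''=2\eta m$, $0<G'\leq8\eta$ and $Q\geq4b^2\geq3a^2$. So $\cS\Phi\geq mQ(\eta-\frac{256}3\eta^2)-O(Q)$, which gives \eqref{margin}.

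For $F_1$ put $\theta=e^{-a^2}$. At active points $g\geq-a^2\theta^2/2$. Indeed, for $a\geq1/20$ this holds since $g\to0$, and for $a\leq1/20$ the inequality $F_1\geq F_2$ gives $g\geq-a^4$. Hence $Q/4\geq1-\theta+a^2\theta^2/2$. Now \eqref{quad} reads
$$\cS\Phi=G'^2\big[\mu Q/2-2m(1-\theta)+O(a^2)\big]+Q\big[2\mu-2m(1-\theta)+O(1)\big].$$
The first bracket is at least $a^2(\mu\theta^2-2|\mu-m|-O(1))$. The second is at least $2m\theta-2|\mu-m|-O(1)$. Since $|\mu-m|=m(O(\kappa^2)+o(1))$, $\theta\geq e^{-49}$ and $b\leq a$, we get \eqref{margin}.

Finally let $u=A(a)-b^2$. In either metric,
$$\cS\Phi=G''|\nabla u|^2+(G'^2+|\nabla u|^2)\Delta u-\Hess u(\nabla u,\nabla u).$$
By \eqref{coord}, passing to the metric of $\MM$ changes $|\nabla u|^2$ and the Hessian term by $O(\kappa^2|z|^2)$, and $\Delta u$ by $O(\kappa^2m|z|^2)$. As $G''=O(m(1+G'^2))$, the total change is less than \eqref{margin} when $\kappa$ is small.
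\end{proof}

\section{Proof of Theorem \ref{thmH}}

Fix a small $\kappa>0$, at most $\min(\kappa_0,\delta/6)$. In this section constants may depend on $\kappa$ but not on $m$. Define $r_0>7$ by $\kappa\sn r_0=1$, so that $r\geq r_0$ implies $a>b$. Let $r_1=r_0+1$ and
$$\eps_1(r)=2e^{\Lambda_1(4-\min(r,r_1)^2)},\qquad \eps_2(r)=-\log\big(1-e^{-\Lambda_2(r-r_0)}\big)\quad(r>r_0).$$
Here $\Lambda_1$ is a large constant, and $\Lambda_2>12/\kappa$ is so large that $\eps_2(r_1)<\eps_1(r_1)$. For $0<t<h$ consider the regions
\begin{align*}
V_0&=\{a\leq7,\ b<f_0\},\\
V_1&=\{\rho+\eps_1(r)<1+g(t)/2\},\\
V_2&=\{r>r_0,\ \rho+\eps_2(r)<c(t)\},\\
V_3&=\{t>h/2,\ \rho+m^{2/3}\eps_1(r)<c(t)\}.
\end{align*}
When $b$ increases with $a$ fixed, $\rho$ increases and $r$ does not. So their union has the form $\{b<f_-(a,t)\}$.

\medskip
{\bf Claim 1:} $f_-$ is a lower barrier on $\R^p\times(0,h)$.

\smallskip
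{\it Proof of Claim 1.} Points with $a\geq7$ and $b\leq1-e^{-49}/2$ have $r\geq6$, so they lie in $V_1$. Hence $V_0$ is not active at $a=7$. The region $V_3$ is empty near $t=h/2$. So $f_-$ is locally Lipschitz. By the choice of $\Lambda_2$, neither $V_1$ nor $V_3$ is active for $r\geq r_1$. Active points of $V_1$ and $V_2$ have $a\geq2$, hence $\rho\geq1/2$ by \eqref{f0}. Active points of $V_3$ have $\ct\rho=O(\sqrt m)$.

We apply \eqref{fermi} to each piece. For $V_1$ we have $K=\mu$ and $1/2\leq\rho\leq1$, so $\varsigma^2(K-H(\rho))\geq-Cm\eps_1-o(m)$ with $C$ absolute. Also $-m\ct(r)\eps_1'\geq2\Lambda_1m\eps_1$, and the last fraction is at least $-O(1)$. Since $\eps_1$ is bounded below, the sum is positive if $\Lambda_1>C$.

For $V_2$ and $V_3$ we have $K=H(c)$ with $c=\rho+\eps$. Then
\begin{equation}\label{Hdiff}
\varsigma^2(H(\rho)-H(c))\leq m\ct\rho\,\frac{\cs\rho\,\sn\eps}{\sn c}\leq m\ct\rho\,\min(1,\eps\ct c).
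\end{equation}
For $V_3$ this is $O(m^{3/2})$, and the last fraction in \eqref{fermi} is at least $-O(m^{4/3})$. The term $-m\ct(r)\eps'$ is at least a positive constant times $m^{5/3}$, so it dominates.

For $V_2$, \eqref{Hdiff} is at most $6m\eps_2$. We have
$$|\eps_2'|=\Lambda_2(e^{\eps_2}-1)\geq\Lambda_2\eps_2,\qquad \eps_2''=\Lambda_2|\eps_2'|+\eps_2'^2 .$$
If $\eps_2\geq2$ then $c\geq2$, so $Kc'^2\geq2+c'^2$ and the terms in $\eps_2'^2$ have a nonnegative sum. If $\eps_2\leq2$ then $|\eps_2'|\leq7\Lambda_2$. In both cases \eqref{fermi} is at least $|\eps_2'|(m\kappa-6m/\Lambda_2-15\Lambda_2)>0$. The claim is proved.

\medskip
Next let $\Phi=a^2+4-b^2$. On $\{\Phi=0\}$, \eqref{coord} gives $\Delta\Phi=-8(n+1)\kappa^2$, $|\nabla\Phi|^2\geq4|z|^2$ and $|\Hess\Phi(\nabla\Phi,\nabla\Phi)|\leq C|\nabla\Phi|^2$. So $\sqrt{a^2+4}$ is a strict supersolution for large $m$. By \eqref{fermi}, the tube $\sn c(t)$ is a solution. Let
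$$f_+=\min\big(\sn c(t),\sqrt{a^2+4}\,\big)\ \text{ for } t\leq h/2,\qquad f_+=\sn c(t)\ \text{ for } t\geq h/2 .$$
The tube is not a strict supersolution, but the Barrier Lemma still applies. Indeed, in its proof a positive maximum of $w-w_+$ could only occur where the tube alone is active. There $w$ and $w_+$ solve the same equation, with the same right side. By the strong maximum principle the set of such maxima is open and closed, and it misses $\partial D$, so it is empty.

We have $f_-<f_+$. Since $V_1,V_2\subset\{b<a\}$, we also have $f_-<\sqrt{a^2+t}$ for $t\leq h/2$. Let $D_i$ be $\{q\leq R_i,\ 1/i\leq t\leq h-1/i\}$ with its corners rounded, where $R_i\to\infty$ slowly. Choose smooth boundary values between $f_-$ and $f_+$, equal to $\sqrt{a^2+1/i}$ on the bottom face. The Barrier Lemma, with $\Psi$ constant, gives solutions on $D_i$.

By Remark \ref{limit}, a subsequence converges to a solution $f$ on $\R^p\times(0,h)$ with $f_-\leq f\leq f_+$, which satisfies (1) of the Reflection Lemma. Conditions (2), (3) and (4) come from $V_3$, $V_0$ and $f_+$ respectively. Rescale the resulting $\Sigma$ so that $\MM$ has curvature $-1$. It then lies in a slab of height $2\kappa h\leq8\kappa/m<\delta\pi/(n-1)$. This proves Theorem \ref{thmH}. \qed

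\section{Proof of Theorem \ref{thmE}}

Now $\kappa=0$, so $r=a$, $\rho=b$ and $1+c'^2=c^{2m}$. It is enough to treat $n=2p$, since we may take a product with $\R$. We write $X\lesssim Y$ if $X\leq m^CY$ with $C$ absolute, and we put
$$j=m^{2/3},\qquad k=m^{3/4},\qquad \eps_0=e^{-\sqrt m}.$$
We will use barriers for $a\leq7$ and a contraction for $a\geq5$. The barriers approach the neck at the rate $a^{-j}$. The outer solution approaches it at the much faster rate $a^{-k}$, and this will let us match the two.

\subsection*{Coordinates along the neck}
Parametrize the curve $b=c(t)$ by arc length as $(c(\ell),\tau(\ell))$, with $\ell=0$ at the waist. Then $\omega:=\dot\tau=c^{-m}$. The two halves of the curve are $t=d(b)$ and $t=h-d(b)$, where
\begin{equation}\label{d}
d(b)=\int_b^\infty\frac{ds}{\sqrt{s^{2m}-1}},\qquad d(\sigma b)\leq\sigma^{1-m}d(b)\ \text{ for }\sigma\geq1 .
\end{equation}
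Let $\chi$ be smooth and nonincreasing, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. For $a\geq2$ define $\ell_a<0$ by $c(\ell_a)=a$, and put
$$T(a,\ell)=\tau(\ell)-\chi(m\ell)\,d(a).$$
Then $T_\ell\geq\omega$, and $T(a,\cdot)$ maps $[\ell_a,\infty)$ onto $[0,h)$. We use $(a,\ell)$ as coordinates, with $t=T$, and write
$$f=f_*+v,\qquad f_*(a,T(a,\ell))=c(\ell).$$
Thus $f_*(a,0)=a$, and $1\leq f_*\leq\min(a,c(t))$ for $t\leq h/2$. For $t\geq h/2$ we have $f_*=c(t)$, and we use this formula for all $a\geq0$.

Let $\cE(v)$ be the left side of \eqref{pde} minus the right side. Put $B=c(\ell)+v$, and let $\gamma$ be the metric induced by $(a,\ell)\mapsto(a,B,T)\in\R^3$. The chain rule gives
$$\cE(v)=\mathcal AB-\frac mB-\frac{B_\ell}{T_\ell}\mathcal AT,\qquad \mathcal A=\gamma^{\alpha\beta}\partial_\alpha\partial_\beta+\frac ma\partial_a .$$
Let $\cE_0$ be the same expression with $d$ replaced by $0$. Then $\cE_0(0)=0$, and the linearization of $\cE_0$ at $0$ is
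$$L=\partial_a^2+\frac ma\partial_a+P,\qquad P=\omega^{-1}\partial_\ell(\omega\,\partial_\ell)+\frac m{c^2}.$$

\medskip
{\bf Claim 2:} Regard $\cE$ and $\cE_0$ as functions of $(a,\ell)$ and of the $2$-jet of $v$, where $a\geq2$, $\ell\geq\ell_a$, $B\geq1/2$, $|v_\ell|\leq1/2$ and $|Dv|+|D^2v|\leq m^2$. Then $\cE_0$ and its derivatives of any fixed order are $\lesssim1$, while $\cE-\cE_0$ and its derivatives are $\lesssim a^{1-m}$.

\smallskip
{\it Proof of Claim 2.} We have $\det\gamma=(B_aT_\ell-B_\ell T_a)^2+B_\ell^2+T_\ell^2\geq1/4$ and $\dot\omega/\omega=-m\dot c/c$. This gives the first assertion. For $\ell\geq0$, $\cE=\cE_0$. For $-1/m\leq\ell\leq0$ we have $\omega\geq1/3$, and the bound follows from \eqref{d} and its derivatives. For $\ell\leq-1/m$ the only term in doubt is $B_\ell\omega^{-1}(\gamma^{aa}d''+md'/a)$. Since $d''/(1+d'^2)+md'/a=0$,
$$\gamma^{aa}d''+\frac ma d'=d''\Big(\frac{d'^2}{1+d'^2}-\frac{(B_a\omega+B_\ell d')^2}{\det\gamma}\Big).$$
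Here $c\leq a$, so $|d'(a)|\leq2\omega$, and division by $\omega$ is harmless. The claim is proved.

\subsection*{The inner barriers}
Put
$$\eps_-=4\Big(\frac{10}{1+a^2}\Big)^{j/2},\qquad \eps_+=m^{-5/6}\Big(\frac3a\Big)^j,\qquad \beta=(a^j+2^j)^{1/j}.$$
The last function is modelled on the sub-calibration of the Simons cone in \cite{DP}. On $\{a\leq7\}$ let $f_-=\max(f_0,f_*-\eps_-)$, and let $f_+$ be the minimum of
$$c(t)+e^{-a^2}/m,\qquad \beta(a)\ \ (\text{for } t\leq h/2),\qquad f_*+\eps_+\ \ (\text{for } a\geq3).$$
Clearly $f_-<f_+$. Since $\beta-a\geq(2/7)^j/j$ for $5\leq a\leq7$, the definitions and \eqref{f0} give
\begin{align}
f_-\leq f_*+v\leq f_+\ &\Longrightarrow\ |v|\leq e^{-j/5} &&(4\leq a\leq7),\label{in}\\
|v|\leq e^{-2j}\ &\Longrightarrow\ f_-\leq f_*+v\leq f_+ &&(5\leq a\leq7).\label{out}
\end{align}

\medskip
{\bf Claim 3:} $f_-$ and $f_+$ are lower and upper barriers.

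\smallskip
{\it Proof of Claim 3.} The piece $f_*-\eps_-$ is negative if $a\leq3$ and $t\leq h/2$, so it is not active at the edge of its domain. Where it is active, $B\geq\delta_0m^{-1/2}$ by \eqref{f0}. So \eqref{fermi} gives
$$\cE_0(-\eps_-)\geq\eps_-\Big(\frac{j(m-j-2)}{1+a^2}-\frac{m^{3/2}}{\delta_0}\Big)\geq\eps_- .$$
For $t\geq h/2$ we have $\cE=\cE_0$. At active points with $t\leq h/2$ we have $a>3$, $B\geq1/2$ and $e^{-j}\leq\eps_-\leq7$. There Claim 2 shows that $\cE(-\eps_-)>0$.

For a positive function $\eps(a)$, \eqref{fermi} gives
$$\cE_0(\eps)\leq m\eps+m\eps'/a+m\eps'^2+\max(\eps'',0).$$
This is negative for $\eps=e^{-a^2}/m$, which settles the first piece of $f_+$. For $\eps=\eps_+$ it is at most $-\eps_+$, because $j\eps_+\leq m^{-1/6}$. So $\cE(\eps_+)<0$ by Claim 2. For $\beta$, put $\sigma=a/\beta<1$. Then
$$\beta''=\frac{(j-1)\sigma^{j-2}(1-\sigma^j)}\beta<\frac{m(1-\sigma^{j-2})}\beta=\frac m\beta-\frac{m\beta'}a,$$
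so $\beta$ is a strict supersolution. It is not active at $t=h/2$.

It remains to see that $f_*+\eps_+$ is not active at $a=3$. This is clear for $t\geq h/2$. For $t\leq h/2$ we have $d(f_*)\leq t+d(3)\leq2d(\min(c(t),3))$. By \eqref{d}, $f_*\geq\min(c(t),3)-O(1/m)$. The minimum of the other two pieces is at most $\min(c(t),3)+O(1/m)$, while $\eps_+(3)=m^{-5/6}$. The claim is proved.

\subsection*{The outer problem}
Let $\Omega$ be $\{a>5,\ \ell>\ell_a\}$ with its corner rounded at scale $1/m$, inside $\{a<5+1/m,\ \ell<\ell_a+1\}$. Let $\|v\|_{i,\nu}$ be the supremum, over the points of $\Omega$, of $(a/5)^\nu$ times the $C^{i,1/2}$ norm of $v$ on the part of $\Omega$ within distance $1/m$ of the point.

\medskip
{\bf Claim 4:} There is a linear operator $\mathcal G$ such that $v=\mathcal G\phi$ satisfies
$$Lv=\phi\ \text{ in }\Omega,\qquad v=0\ \text{ on }\partial\Omega,\qquad \|v\|_{2,k-1}\lesssim\|\phi\|_{0,k+6}.$$
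On bounded sets, $\mathcal G$ is continuous for locally uniform convergence.

\smallskip
{\it Proof of Claim 4.} We first recall why the catenoid has just one unstable mode (cf.\ \cite{TZ}). The operator $P$ is self-adjoint on $\mathcal H=L^2(\R,\omega\,d\ell)$, and the measure has total mass $h$. It annihilates $\dot c/\omega$, which vanishes only at $\ell=0$. So its quadratic form is nonpositive on functions that vanish at $0$, and its positive spectral subspace has dimension at most one. Testing with the constant $1$ and using \eqref{d}, we find an eigenvalue $\lambda\in[m/2,m]$.

Let $\psi$ be the eigenfunction with $\psi(0)=1$; it is even and positive. For $\ell>0$, the derivative of $\omega\dot\psi$ is $(\lambda-m/c^2)\omega\psi$, which is first negative and then positive. If $\omega\dot\psi$ became positive it would increase from then on, and $\psi$ would not be in $\mathcal H$. So $0<\psi\leq1$. The equation then gives $|\dot\psi|+|\ddot\psi|+\|\psi\|^{-1}\lesssim1$. If $\Pi$ is the orthogonal projection onto $\psi$, then $P-\lambda\Pi\leq0$.

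Extend functions on $\Omega$ by zero, and put $|\phi|_\nu=\sup_a(a/5)^\nu\|\phi(a,\cdot)\|_{\mathcal H}$.

\smallskip
\emph{The stable part.} Let $\nu=k+2$. If $w\in H^1_0$ has bounded support and $Z=(a/5)^\nu w$, integration by parts gives
$$-\int\langle(L-\lambda\Pi)w,w\rangle\Big(\frac a5\Big)^{2\nu}a\,da\geq\int\Big(a\|Z_a\|^2+\frac{\nu(m-1-\nu)}a\|Z\|^2\Big)da .$$
By the Fredholm alternative, the Dirichlet problem $(L-\lambda\Pi)w=\phi$ is uniquely solvable on bounded subdomains of $\Omega$. By Cauchy--Schwarz the right side above is then $\lesssim|\phi|_{k+5}^2$, and it also controls $\sup_a\|Z\|^2$. Take weak limits along an exhaustion, using a fixed ultrafilter to keep linearity. We obtain $w$ on $\Omega$, vanishing on $\partial\Omega$, with
$$(L-\lambda\Pi)w=\phi,\qquad |w|_{k+2}\lesssim|\phi|_{k+5}.$$

\emph{The unstable mode.} Let $\cD=\partial_a^2+(m/a)\partial_a+\lambda$ and suppose $|\sigma(a)|\leq(5/a)^{k+2}$. We solve $\cD\alpha=\sigma$ on $[5,\infty)$, linearly in $\sigma$, with
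\begin{equation}\label{alpha}
\alpha(5)=0,\qquad |\alpha|+|\alpha'|\lesssim(5/a)^k .
\end{equation}
The increasing function $V=\lambda-k(m-1-k)/a^2$ equals $1$ at a point $a_*$ with $k/2\leq a_*^2\leq3k$. On $[5,a_*]$,
$$\cD a^{-k-1}=\Big(V-\frac{m-2-2k}{a^2}\Big)a^{-k-1}\leq-a^{-k-1}.$$
So there is a unique solution on this interval with $\alpha(5)=\alpha(a_*)=0$, and it satisfies \eqref{alpha}. Continue it beyond $a_*$ and write $\alpha=(5/a)^kZ$. Then
$$Z''+\frac{m-2k}aZ'+VZ=(a/5)^k\sigma .$$
For $a\geq a_*$, the derivative of $(Z^2+Z'^2/V)^{1/2}$ is therefore at most $(5/a)^2$. This proves \eqref{alpha}.

Now choose $\alpha$ with $(\cD\alpha)\psi=-\lambda\Pi w$. Let $\zeta(\ell-\ell_a)$ be a cutoff that is $0$ for $\ell\leq\ell_a+1$ and $1$ for $\ell\geq\ell_a+2$. Then $w+\alpha\psi\zeta$ vanishes on $\partial\Omega$, and
$$L(w+\alpha\psi\zeta)=\phi+E,\qquad |E|\lesssim(5/a)^k|\phi|_{k+5}.$$
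The error $E$ is supported in $\ell_a\leq\ell\leq\ell_a+2$. There $c\geq a-2\geq\sqrt a$, so $\omega\leq a^{-m/2}$. Hence $|E|_{k+5}\lesssim5^{-m/4}|\phi|_{k+5}$. A Neumann series gives an exact solution $v=\mathcal G\phi$ with $|v|_k\lesssim|\phi|_{k+5}$.

\smallskip
\emph{Pointwise bounds.} Suppose $\|\phi\|_{0,k+6}\leq1$. Elliptic estimates on disks of radius $1/m$ in the $(a,\ell)$-plane give $|v|\lesssim(5/a)^kc^{m/2}$. Homotheties of the catenoid that fix an asymptotic plane show that
$$J=c+d(c)\sqrt{c^{2m}-1}$$
satisfies $PJ=0$ for $\ell\neq0$. We have $c\leq J\leq2c$ and $L((5/a)^kJ)\leq-(5/a)^{k+2}$.

The function $J+|\dot c|/\omega\geq c^m$ is annihilated by $L$ for $\ell\neq0$, and $v/c^m\to0$ at infinity. So the maximum principle applies on any subdomain of $\Omega\cap\{\ell\neq0\}$. It gives $|v|\lesssim(5/a)^kJ$. In particular $|v|\lesssim(5/a)^{k-1}$ where $c\leq a$. In the remaining region $\{\ell>0,\ c>a\}$ we have $L(5/a)^{k-1}\leq-(5/a)^{k+1}$, so the same bound holds there. Schauder estimates finish the proof of the inequality.

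Finally, if $\|\phi_i\|_{0,k+6}$ is bounded and $\phi_i\to0$ locally uniformly, then $|\phi_i|_{k+5}\to0$. So $\mathcal G\phi_i\to0$ locally. The claim is proved.

\medskip
Let $\Omega_0=\overline\Omega\cap\{a\leq5+2/m\}$, and let $\cK$ be the set of functions $u$ on $\Omega_0$ with $\|u\|_{2,0}\leq\eps_0$. Let $\xi(a)$ be a cutoff that is $1$ for $a\leq5+1/m$ and $0$ for $a\geq5+2/m$. For $u\in\cK$ and $\|U\|_{2,k-1}\leq\sqrt{\eps_0}$, Claim 2 gives
$$\|\cE(\xi u+U)-LU\|_{0,k+6}\lesssim\eps_0 ,$$
and this expression has Lipschitz constant $\lesssim\sqrt{\eps_0}$ in $U$. So $U\mapsto\mathcal G(LU-\cE(\xi u+U))$ is a contraction of that ball. If $U$ is its fixed point, then $\Theta(u)=\xi u+U$ satisfies
\begin{equation}\label{theta}
\cE(\Theta(u))=0\ \text{ in }\Omega,\quad \Theta(u)=\xi u\ \text{ on }\partial\Omega,\quad \|\Theta(u)\|_{2,k-1}\lesssim\sqrt{\eps_0}.
\end{equation}
Since $k/j\to\infty$, it follows that
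\begin{equation}\label{small}
|\Theta(u)|\leq e^{-2j}\quad\text{for } a\geq11/2 .
\end{equation}
By Arzel\`a--Ascoli and the uniqueness of the fixed point, $\Theta$ is continuous for locally uniform convergence. In this topology $\cK$ is a closed convex subset of $C^0(\Omega_0)$, hence a retract \cite{Du}. Composing with a retraction, we extend $\Theta$ continuously to $C^0(\Omega_0)$ without changing its image.

\subsection*{The matching}
Let $D$ be $\{a<7,\ 0<t<h\}$ with its lower corner rounded inside $\{a>6,\ t<h/2\}$. Take smooth compact convex domains $D_i\subset\{a\leq7,\ 0<t<h\}$ that converge smoothly to $D$ on compact subsets of $\{t<h\}$, and coincide with $\{1/i\leq t\leq h-1/i\}$ for $a\leq6$.

Given $f\in C^0(D_i)$, extend it beyond the top and bottom faces so that it is independent of $t$ there. Let $v_f$ be the restriction of $f-f_*$ to $\Omega_0$. Let $\vartheta(a)$ be a cutoff that is $0$ for $a\leq11/2$ and $1$ for $a\geq6$, and put
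$$\Psi[f]=(1-\vartheta)\Psi_i+\vartheta\,\big(f_*+\Theta(v_f)\big).$$
Here $\Psi_i=\sqrt{a^2+1/i}$ on the bottom face and $\Psi_i=f_*$ on the top face. For large $i$, $\Psi_i$ lies between $f_-$ and $f_+$. By \eqref{small} and \eqref{out}, so does $\Psi[f]$.

The Barrier Lemma gives solutions $f_i$ on $D_i$ with boundary values $\Psi[f_i]$. By Remark \ref{limit} and the continuity of $\Theta$, a subsequence converges to a solution $f=f_*+v$ on $D$ with $f_-\leq f\leq f_+$. It satisfies (1) of the Reflection Lemma for $a<6$, and $v=\Theta(v_f)$ on $\partial D\cap\{a\geq6,\ t<h\}$.

\medskip
{\bf Claim 5:} $v_f\in\cK$.

\smallskip
{\it Proof of Claim 5.} Let $S$ and $S_*$ be the graphs of $f$ and $f_*$ over $\{4<a<6\}$, viewed as surfaces in $\R^3=\{(a,b,t)\}$. Both are bounded by the line $\{a=b,\ t=0\}$. The curvature of $S_*$ is $\lesssim1$. By \eqref{in}, the region between $S$ and $S_*$ lies within distance $e^{-j/5}$ of $S_*$.

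By \eqref{pde}, the mean curvature of $S$ is $(m/f-mf_a/a)/W$, which is at most $3m$ in absolute value. Extend the unit normal of $S$ by translation in $b$, and apply the divergence theorem between $S$ and $S_*$. Take a ball of radius $m^{-C_0}$ centered on $S_*$, with $C_0$ a large absolute constant. In this ball, the area of $S$ exceeds that of $S_*$ by an amount $\lesssim e^{-j/5}$. So Allard's theorem applies to $S$; near the line we apply it to the union of $S$ with its image under the half-turn. Thus $S$ is $C^1$-close to $S_*$. By Schauder estimates, its local graph functions have derivatives $\lesssim1$.

Where $|\dot c|\leq3/4$, both $f$ and $f_*$ have bounded slope. Their difference solves a linear uniformly elliptic equation whose coefficients are $\lesssim1$ and whose right side is $\lesssim4^{-m}$, by Claim 2. So $v$ is $\lesssim e^{-j/5}$ in $C^3$ there.

Where $|\dot c|\geq1/2$, write $S$ and $S_*$ as graphs $t=\mathcal T(a,b)$ and $t=\mathcal T_*(a,b)$. Then $|\partial_b\mathcal T_*|\geq\omega$, all derivatives of $\mathcal T_*$ of fixed positive order are $\lesssim\omega$, and
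\begin{equation}\label{impl}
\mathcal T(a,c+v)=\mathcal T_*(a,c).
\end{equation}
Hence $|\mathcal T-\mathcal T_*|\lesssim\omega e^{-j/5}$. This difference vanishes on the line. It solves a linear equation as before, now with right side $\lesssim\omega4^{-m}$, since the weighted mean curvature of $S_*$ is $\cE(0)/W$ and $1/W\lesssim\omega$. So it is $\lesssim\omega e^{-j/5}$ in $C^3$. Dividing \eqref{impl} by $\omega$ and using the implicit function theorem, we find that $v$ is $\lesssim e^{-j/5}$ in $C^3$ here too. This is much smaller than $\eps_0$, and the claim is proved.

\medskip
By Claim 5, the retraction does not move $v_f$. So $\hat v=\Theta(v_f)$ agrees with $v$ on the boundary of $\Omega\cap D$, in the coordinates $(a,\ell)$. We show that they agree inside. The function $Z=a^{-k}\cosh(\ell/m)$ satisfies $LZ\leq-Z$ for $5\leq a\leq7$. If $v\neq\hat v$, then $|v-\hat v|/Z$ has a positive interior maximum $\sigma$, since $v$ and $\hat v$ are bounded. Say $v=\hat v+\sigma Z$ at that point; the other sign is treated in the same way. There the $2$-jet of $\sigma Z$ is $\lesssim\sigma Z\lesssim\sqrt{\eps_0}$. Ellipticity and Claim 2 give
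$$0=\cE(v)\leq\cE(\hat v+\sigma Z)\leq\sigma LZ+m^C\sqrt{\eps_0}\,\sigma Z<0,$$
a contradiction.

So $f_*+\hat v$ extends $f$ to a solution on $\R^p\times(0,h)$. By \eqref{theta} and the barriers, it satisfies (1)--(4) of the Reflection Lemma. This gives the hypersurface $\Sigma$.

It remains to bound the curvature. For $a\geq6$, \eqref{theta} bounds the curvature of $M$. For $a\leq6$ and $b\to\infty$, view $M$ as a graph of bounded mean curvature in $\R^{p+2}=\{(x,b,t)\}$. It lies between two fixed $b$-translates of $\{b=c(t)\}$. The area comparison of Claim 5 and Allard's theorem show that it converges smoothly to $\{t=h\}$. The rest of $M$ is compact. This proves Theorem \ref{thmE}. \qed

\begin{proof}[Proof of the Corollary]
Let $o=(0,0,-h)$. At a distant critical point of the distance to $o$, the normal of $\Sigma$ would be almost horizontal and radial. By the last paragraph and \eqref{theta}, a distant point of $M$ with almost horizontal normal has $b\leq2$ and $a$ large. There the normal is almost orthogonal to $\partial_a$, so it is not radial. The same holds for $\iota(M)$. Hence the critical points form a compact set, and this remains true for $\Sigma\times\R$.

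For large $R$, then, $\Sigma\cap\overline B_R(o)$ is a compact manifold whose interior is diffeomorphic to $\R^n$. It is contractible with simply connected boundary, so it is a ball \cite[\S9]{Mi}. Translate $o$ to the origin and rescale by $1/R$. A fixed vertical point of $M$ has $|A|\neq0$, because the normal there has a nonzero $b$-component. For large $R$ its image has the required properties.
\end{proof}

\end{document}
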